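\documentclass[11pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm,a4wide}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{notation}[theorem]{Notation}
\newtheorem{assumption}[theorem]{Assumption}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\eps}{\varepsilon}
\newcommand{\R}{\mathbb R}
\newcommand{\ud}{\,\mathrm d}
\newcommand{\hp}{\hat\phi}
\newcommand{\ol}{\overline}
\newcommand{\jb}[1]{\langle #1\rangle}
\newcommand{\av}[1]{\big\langle\!\big\langle #1\big\rangle\!\big\rangle}
\newcommand{\A}{\mathcal A}
\newcommand{\B}{\mathcal B}
\newcommand{\Co}{\mathcal C}
\newcommand{\E}{\mathcal E}
\newcommand{\Q}{\mathcal Q}
\newcommand{\Ra}{\mathcal R}
\newcommand{\T}{\mathcal T}
\newcommand{\ord}{\operatorname{ord}}

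\title{Convergence to the Lenard--Balescu equation from the truncated BBGKY hierarchy with dynamical screening}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study Bogolyubov's closed system for the velocity distribution and the pair correlation of a homogeneous gas in three dimensions, with the collective terms retained. We prove that on the kinetic timescale its solutions converge, at the optimal rate, to the solution of the nonlinear Lenard--Balescu equation. The data may be far from equilibrium, no noise is added, and the convergence holds as long as the limit is regular and Penrose stable. The Fourier transform of the potential is assumed to be bounded and to decay like $|k|^{-p}$ with $2<p\le4$. This justifies Bogolyubov's adiabatic hypothesis for the closed system, whose nonlinear limit had been established only with the screening removed.
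\end{abstract}

\tableofcontents

\section{Introduction}

The Lenard--Balescu equation \cite{Bal,Gue,Len} describes the relaxation of a gas with weak, collective interactions, and its derivation is a long-standing open problem. The formal argument goes back to Bogolyubov \cite{Bog} and has two steps. First the BBGKY hierarchy is closed at the level of pair correlations. Then the pair correlation is assumed to follow the velocity distribution adiabatically. In this paper we prove the second step on the kinetic timescale, for potentials whose Fourier transform decays algebraically.

Let us describe the scaling. Particles in $\R^3$ have number density $\eps^{-1}$ and interact through the potential $\eps\phi$. Initially they are independent and homogeneously distributed, with velocity distribution $u_0$. We measure time in units of $\eps^{-1}$ and write the two-particle function as $u_\eps\otimes u_\eps+\eps g_\eps$. Discarding three-particle correlations and the other terms of order $\eps^2$, and taking the Fourier transform in the relative position, one obtains Bogolyubov's system (see \cite[Section 1.1]{VW2}):
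\begin{align}
\partial_tu_\eps(v)&=-\nabla\cdot\iint ik\,\hp(k)\,g_\eps(k,v,v')\ud v'\frac{\mathrm dk}{(2\pi)^3},\label{eq:u}\\
\eps\partial_tg_\eps+ik\cdot(v-v')g_\eps
&=i\hp(k)\,k\cdot\nabla u_\eps(v)\Big(u_\eps(v')+\int g_\eps(k,v'',v')\ud v''\Big)\notag\\
&\quad-i\hp(k)\,k\cdot\nabla u_\eps(v')\Big(u_\eps(v)+\int g_\eps(k,v,v'')\ud v''\Big),\label{eq:g}
\end{align}
with $u_\eps(0)=u_0$ and $g_\eps(0)=0$. Here $\hat f(\eta)=\int e^{-i\eta\cdot v}f(v)\ud v$. The system is time reversible. The two integrals in \eqref{eq:g} are the collective terms, which produce dynamical screening.

If $g_\eps$ is replaced by the steady state that \eqref{eq:g} selects for frozen $u_\eps$, then \eqref{eq:u} becomes the Lenard--Balescu equation
\begin{equation}\label{eq:LB}
\partial_tu=\Co(u):=\nabla\cdot\iint\frac{\pi\,k\otimes k\,\hp(k)^2\,\delta(k\cdot(v-v'))}{|\E(k,k\cdot v/|k|;u)|^2}\big(u(v')\nabla u(v)-u(v)\nabla u(v')\big)\ud v'\frac{\mathrm dk}{(2\pi)^3},
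\end{equation}
where $\E$ is the dielectric function
\begin{equation}\label{eq:diel}
\E(k,z;f)=1+\hp(k)\int_0^\infty e^{i\sigma z}\,\sigma\hat f(\sigma k/|k|)\ud\sigma,\qquad\Im z\ge0 .
\end{equation}
We call a function $f(t,v)$ on $[0,T]\times\R^3$ \emph{stable} if $|\E(k,z;f(t))|$ is bounded away from zero, uniformly in $t\in[0,T]$, $k\ne0$ and $\Im z\ge0$. This is Penrose's condition \cite{Pen}.

Without the collective terms, the expected limit is the Landau equation. Consistency was shown in \cite{BPS}. Convergence was proved by Vel\'azquez and Winter \cite{VW1} with a cutoff on small relative velocities, and by Winter \cite{W} without it. These two results hold for short times, near a Maxwellian, and for $\hp(k)=(1+|k|^2)^{-3/2}$.

With the collective terms, the relaxation of \eqref{eq:g} for a \emph{fixed} velocity distribution was proved in \cite{VW2}. Starting from Newton's equations, the Lenard--Balescu operator has been identified in \cite{DSR,D} on timescales too short for the distribution to change. In \cite{DSR}, the merely weak relaxation of the pair correlation is named as one of the two main obstacles to a derivation. The kinetic timescale is reached in \cite{DLB,BLB} for a tagged particle, in models without screening whose limit is a linear Landau equation. For the Cauchy problem for \eqref{eq:LB} we refer to \cite{DW,JN}. To our knowledge, even the existence of solutions of \eqref{eq:u}--\eqref{eq:g} on a time interval independent of $\eps$ was not known.

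We work with the following potentials, writing $\jb k=(1+|k|^2)^{1/2}$.

\begin{assumption}\label{ass}
The function $\hp$ is real, even and continuous. There are $p\in(2,4]$ and $c,C,\rho_0>0$ such that $|\hp(k)|\le C\jb k^{-p}$ for all $k$, and $|\hp(k)|\ge c|k|^{-p}$ for $|k|\ge\rho_0$.
\end{assumption}

Examples are the potential of \cite{VW1,W}, the potential $e^{-|x|}$, the regularized Yukawa potentials $(e^{-a|x|}-e^{-a'|x|})/|x|$ with $0<a<a'$, and the singular potentials $|x|^{-s}e^{-|x|}$ with $0<s<1$. Any even Schwartz function may be added to them, and no smallness is required. The condition $p>2$ is the one under which the $k$-integral in \eqref{eq:LB} converges.

Let $X^m$ be the Sobolev space with norm $\|f\|_m^2=\sum_{|\alpha|+|\alpha'|\le m}\|v^{\alpha'}\partial^\alpha f\|_{L^2}^2$. In a solution of \eqref{eq:u}--\eqref{eq:g}, we require that $u_\eps\in C([0,T];X^{10})$ is real and that $g_\eps(\cdot,k)\in C([0,T];L^1(\R^6))$ solves \eqref{eq:g} in Duhamel form for each $k\neq0$. Equation \eqref{eq:u} is understood in the sense of distributions, with the $v'$-integral taken first. We can now state our result.

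\begin{theorem}\label{thm:main}
Let $\phi$ satisfy Assumption~\ref{ass} and let $n\ge16$ be even.
\begin{enumerate}
\item[(i)] Let $T<\infty$, and let $u\in W^{1,\infty}(0,T;X^{n+10})$ be a stable solution of \eqref{eq:LB} whose values are probability densities. There are $\eps_0,C>0$ such that, for $\eps\le\eps_0$, the system \eqref{eq:u}--\eqref{eq:g} with $u_0=u(0)$ has a unique solution on $[0,T]$ with $u_\eps\in L^\infty(0,T;X^n)$, and
\begin{equation}\label{eq:rate}
\sup_{0\le t\le T}\|u_\eps(t)-u(t)\|_n\le C\eps .
\end{equation}
For every $t\in(0,T]$ and $k\ne0$, the correlation $g_\eps(t,k)$ converges in $\mathcal D'(\R^6)$ to the steady state \eqref{eq:gB} of \eqref{eq:g} associated with $u(t)$.
\item[(ii)] Every stable probability density $u_0\in X^{n+18}$ is the initial value of a solution $u$ as in (i), for some $T>0$.
\end{enumerate}
\end{theorem}

\begin{remark}
(a) The rate \eqref{eq:rate} is optimal if $\Co(u_0)\ne0$, see Subsection~\ref{sec:cons}.

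(b) Near equilibrium, $T$ is arbitrary. Suppose in addition that $\phi\in L^1\cap\dot H^2$ is radial, $\hp\ge0$ and $x\phi\in L^2$, as for $\phi=e^{-|x|}$. Let $u_0=\mathsf m+\sqrt{\mathsf m}f_0\ge0$ have the mass, momentum and energy of a normalized centered Maxwellian $\mathsf m$, with $f_0$ small in $H^{n+20}$. By \cite[Theorem 1]{DW}, equation \eqref{eq:LB} has a global solution $\mathsf m+\sqrt{\mathsf m}f\ge0$ with $\sup_t\|f\|_{H^{n+20}}\le C\|f_0\|_{H^{n+20}}$. It is stable, because $\mathsf m$ is stable \cite{Pen} and $\E$ is Lipschitz on $X^{10}$. By Lemma~\ref{lem:cons} its time derivative is bounded in $X^{n+10}$, so (i) applies.

(c) We do not justify the truncation of the hierarchy. Assumption~\ref{ass} excludes the Coulomb potential, and its lower bound excludes Schwartz potentials. These cases remain open.
\end{remark}

Let us explain where the difficulty lies. Eliminating $g_\eps$ gives an equation for $u_\eps$ with two velocity derivatives and a memory kernel, which has no instantaneous dissipation. The idea that we take from \cite{VW1,W} is that such an equation dissipates \emph{on average in time}. After a Laplace transform, the real part of the kernel controls a weak anisotropic norm of $\nabla u_\eps$, and this norm suffices to absorb the lower order terms. A similar use of positive kernels is classical for Volterra equations \cite{GLS}. In \cite{VW1,W} the kernel is explicit and linear in $u_\eps$, and its time dependence is a small perturbation. With screening, it depends on the whole history of $u_\eps$ through the resolvent $R$ of the linearized Vlasov equation.

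Three observations allow us to recover the dissipation.
\begin{itemize}
\item The screened kernel factorizes exactly as $R\Gamma_0R^*$, where $\Gamma_0$ is the unscreened one. This is a form of Rostoker's superposition principle \cite{Ros,Kro} for a time-dependent distribution; compare \cite{VW2} for the frozen case.
\item The operator $R-1$ gains two time derivatives and carries a factor $\hp(k)$. Hence large wave numbers keep their unscreened dissipation. By Assumption~\ref{ass}, this part alone controls the error terms from all wave numbers.
\item The time dependence of $u_\eps$ costs only the time integral of the dissipation. It is therefore handled by Gronwall's inequality, with no smallness of the data or of $T$.
\end{itemize}
These points are the content of Section~\ref{sec:key}.

\section{Structure of the proof}

In this section we reduce Theorem~\ref{thm:main} to a sequence of lemmas. The uniform estimates are proved in Section~\ref{sec:key}. The elimination of $g_\eps$ and the identification of the limit are in the Appendix.

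\subsection{Functional setting and notation}

\begin{notation}
We write $\|f\|_{m,t}=\operatorname{ess\,sup}_{s\le t}\|f(s)\|_m$. The order of a differential operator with polynomial coefficients is its total degree in $v$ and $\partial$. For even $m$, the norm $\|f\|_m$ is equivalent to $\|\mathcal H^{m/2}f\|_{L^2}$, where $\mathcal H=|v|^2-\Delta$. The spaces $X^m$ are invariant under the Fourier transform, so Sobolev's inequality gives
\begin{equation}\label{eq:sob}
\jb\eta^N|\partial^\alpha\hat f(\eta)|\le C\|f\|_{N+|\alpha|+2}.
\end{equation}
In particular, the Radon transform $\Ra f(\omega,z)=\frac1{2\pi}\int_\R e^{i\sigma z}\hat f(\sigma\omega)\ud\sigma$, which is the integral of $f$ over the plane $\{\omega\cdot v=z\}$, satisfies
\begin{equation}\label{eq:radon}
|\Ra f(\omega,z)|\le C\jb z^{-6}\|f\|_{10}.
\end{equation}
We always write $k=\rho\omega$ with $\rho>0$ and $\omega\in S^2$, and set
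\[
\mathrm d\mu(k)=(2\pi)^{-3}|k|\hp(k)^2\ud k,\qquad\nu=\min(1,p-2).
\]
Then $\int(\rho^{-1}+\rho^\nu)\ud\mu<\infty$. For fixed $k$ we use the fast time $\theta=\rho t/\eps\in[0,\Theta]$, where $\Theta=\rho T/\eps$, and write $f_\theta=f(\eps\theta/\rho)$. Throughout, $0<\eps\le1$.
\end{notation}

A \emph{kernel} is a function $a(\theta,\theta')$ on $[0,\Theta]^2$ that also depends on $k$. It is \emph{causal} if it vanishes for $\theta<\theta'$. We identify kernels with integral operators, so that $aa'$ is a composition and $a^*$ an adjoint. We put $\sigma=\theta-\theta'$; functions of $\sigma$ and $k$ act on kernels by pointwise multiplication.

\begin{definition}[Screened kernels]\label{def:ker}
For real $f\in C([0,T];X^{10})$ let
\begin{equation}\label{eq:ker}
\begin{gathered}
\Gamma_0(\theta,\theta')=\hat f_{\min(\theta,\theta')}(\sigma\omega),\qquad\kappa=\sigma_+\Gamma_0,\\
R=(1+\hp\kappa)^{-1}=1+\hp b,\qquad b=-\kappa R,\qquad\Gamma=R\Gamma_0R^* .
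\end{gathered}
\end{equation}
The inverse exists as a Volterra series. The kernels $\kappa,b$ are causal, and $\Gamma_0,\Gamma$ are Hermitian. For any kernel $a$, with $\theta=\rho t/\eps$, set
\[
\T[a]w(t,v)=\int\!\!\int_0^\theta e^{i\sigma\omega\cdot v}a(\theta,\theta')w_{\theta'}(v)\ud\theta'\ud\mu(k).
\]
Summing over repeated indices, we define
\begin{equation}\label{eq:Q}
\Q[f]w=\partial_j\T[\omega_j\omega_l\Gamma]\partial_lw+\partial_j\T[i\omega_jb]w .
\end{equation}
\end{definition}

Replacing $k$ by $-k$ conjugates the kernels \eqref{eq:ker}, so both terms of \eqref{eq:Q} are real for real $w$. Also, $\Q[f]w(t)$ depends only on the values of $f$ and $w$ on $[0,t]$.

\begin{definition}[Backgrounds]
A \emph{background} is a stable function $F\in W^{1,\infty}(0,T;X^{n+2})$ whose values are probability densities. Given $F$, let $\A^m_{\delta,M}$ be the set of real $f\in C([0,T];X^{10})$ with $\|f-F\|_{10,T}\le\delta$ and $\|f\|_{m,T}\le M$.
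\end{definition}

We fix a background. Constants may depend on $\phi$, $F$, $T$, the regularity indices and the bounds $M,M'$ in the statements, but never on $\eps,k,v,t$. All estimates hold with the same constants on every subinterval $[0,T']$.

\begin{notation}[Dissipation]
For $y\in\R$, $v\in\R^3$ and $\xi\in\mathbb C^3$ let
\begin{equation}\label{eq:B}
q(y,v)[\xi]=\frac{|v\times\xi|^2+\jb y^2|\xi|^2}{\jb v(\jb v^2+y^2)},\qquad
B(y,v)[\xi]=\Big(1+\frac{|y|}{\jb v}\Big)^{4-2p}q(y,v)[\xi].
\end{equation}
For a vector field $Y\in L^2((0,T)\times\R^3)$ we set
\[
\tilde Y_t(\tau,v)=\int_0^te^{-i\tau s}Y(s,v)\ud s,\qquad D_t(Y)=\iint B(\eps\tau,v)[\tilde Y_t(\tau,v)]\ud\tau\ud v .
\]
For $p=3$ this is essentially the dissipation functional of \cite{VW1,W}, with a sharp cutoff in time in place of the exponential weight.
\end{notation}

\subsection{Proof of the main result}

The first step is to close the equation for $u_\eps$.

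\begin{lemma}[Elimination of the correlation]\label{lem:elim}
Let $f\in C([0,T];X^{10})$ be real and $k\ne0$. Equation \eqref{eq:g}, with $f$ in place of $u_\eps$, has a unique solution $g\in C([0,T];L^1(\R^6))$ with $g(0)=0$. The function $h=\int g\ud v'$ satisfies
\begin{equation}\label{eq:h}
h(t,-k,v)=\ol{h(t,k,v)}=\hp(k)\int_0^\theta e^{i\sigma\omega\cdot v}\big(b(\theta,\theta')f_{\theta'}-i\Gamma(\theta,\theta')\,\omega\cdot\nabla f_{\theta'}\big)(v)\ud\theta'.
\end{equation}
\end{lemma}

\begin{lemma}[Bounds for the memory operator]\label{lem:Q}
There is $\delta_0>0$, depending only on $\phi$ and $F$, with the following property. For $m\ge12$, $M>0$ and $f,f_1,f_2\in\A^m_{\delta_0,M}$,
\begin{align}
\|\Q[f]w\|_{L^2(0,t;X^m)}&\le C\|w\|_{m+2,t},\label{eq:Qa}\\
\|\Q[f]w\|_{m-6,t}&\le C\|w\|_{m-4,t},\label{eq:Qb}\\
\|(\Q[f_1]-\Q[f_2])w\|_{L^2(0,t;X^m)}&\le C\|f_1-f_2\|_{m,t}\|w\|_{m+2,t}.\label{eq:Qc}
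\end{align}
\end{lemma}

For $f\in\A^n_{\delta_0,M}$, Lemma~\ref{lem:ker} below and \eqref{eq:h} give $\|h\|_{L^2}\le C|\hp(k)|$. So the $k$-integral in \eqref{eq:u} converges absolutely. Changing $k$ to $-k$ in it, we see that in this class the system is equivalent to
\begin{equation}\label{eq:closed}
\partial_tu_\eps=\Q[u_\eps]u_\eps,\qquad u_\eps(0)=u_0 .
\end{equation}
The core of the paper is the following linear estimate, which loses no derivatives and is uniform in $\eps$.

\begin{theorem}[A priori estimate]\label{thm:apriori}
Let $m\ge12$ be even and $M,M'>0$. There are $\delta_1\in(0,\delta_0/2]$ and $\eps_0,C>0$ such that the following holds for $\eps\le\eps_0$. If $f\in\A^m_{\delta_1,M}$, $\|\partial_tf\|_{10,T}\le M'$ and $S\in L^1(0,T;X^m)$ is real, then
\begin{equation}\label{eq:lin}
\partial_tw=\Q[f]w+S,\qquad w(0)=0,
\end{equation}
has a real solution with
\begin{equation}\label{eq:apriori}
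\|w\|_{m,t}\le C\|S\|_{L^1(0,t;X^m)},\qquad t\le T .
\end{equation}
Every real solution in $L^\infty(0,T;X^{m+2})$ satisfies \eqref{eq:apriori}.
\end{theorem}

It implies that a background which almost solves \eqref{eq:closed} is close to an exact solution.

\begin{proposition}\label{prop:stab}
There are $\beta_0,\eps_0,C>0$ with the following property. Suppose that $\eps\le\eps_0$, $T'\le T$ and
\[
\beta:=\|\Q[F]F-\partial_tF\|_{L^1(0,T';X^n)}\le\beta_0 .
\]
Then \eqref{eq:u}--\eqref{eq:g} with $u_0=F(0)$ has a unique solution on $[0,T']$ with $u_\eps\in L^\infty(0,T';X^n)$. It satisfies $\|u_\eps-F\|_{n,T'}\le C\beta$ and $\|\partial_tu_\eps\|_{n-6,T'}\le C$.
\end{proposition}

\begin{proof}
Let $M=\|F\|_{n,T}+1$. Let $C_0$ be the constant in \eqref{eq:Qb} for $m=n$, and put $M'=C_0M+\|\partial_tF\|_{10,T}$. Take $\delta_1\le1$, $\eps_0$ and a constant $C_1$ for which Theorem~\ref{thm:apriori} holds with both $m=n$ and $m=n-2$.

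For $\lambda\ge1$ set $N_m(w)=\sup_{t\le T'}e^{-\lambda t}\|w\|_{m,t}$. Cutting $(0,t)$ into intervals of length at most $1/\lambda$ and using the Cauchy--Schwarz inequality, we find
\[
\|S\|_{L^1(0,t;X^m)}\le\lambda^{-1/2}\sum_{0\le j<\lambda t}\|S\|_{L^2(0,t-j/\lambda;X^m)} .
\]
By \eqref{eq:Qc} we can therefore fix $\lambda$ so large that
\begin{equation}\label{eq:half}
C_1e^{-\lambda t}\|(\Q[f_1]-\Q[f_2])w\|_{L^1(0,t;X^m)}\le\tfrac12N_m(f_1-f_2)
\end{equation}
for $m\in\{n-2,n\}$, $f_1,f_2\in\A^n_{\delta_0,M}$ and $\|w\|_{m+2,T'}\le M+\|F\|_{n+2,T}$. Choose $\beta_0$ with $2C_1\beta_0e^{\lambda T}\le\delta_1$. Let $\mathcal S$ be the set of real $f\in C([0,T'];X^{n-2})$ with
\[
N_n(f-F)\le2C_1\beta,\qquad\|\partial_tf\|_{10,T'}\le M'.
\]
This set contains $F$ and lies in $\A^n_{\delta_1,M}$. By weak lower semicontinuity it is complete for $N_{n-2}$.

For $f\in\mathcal S$ let $\Psi f=F+w$, where $w\in L^\infty(0,T';X^n)$ solves \eqref{eq:lin} with
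\[
S=(\Q[f]-\Q[F])F+(\Q[F]F-\partial_tF).
\]
This $w$ is unique, by \eqref{eq:apriori} with $m=n-2$. We have $\partial_t\Psi f=\Q[f]\Psi f$. Now \eqref{eq:apriori} and \eqref{eq:half} give $N_n(\Psi f-F)\le2C_1\beta$, and \eqref{eq:Qb} gives $\|\partial_t\Psi f\|_{n-6,T'}\le M'$. Since $n-6\ge10$, interpolation shows that $\Psi$ maps $\mathcal S$ into itself.

The difference $\Psi f_1-\Psi f_2$ solves \eqref{eq:lin} with $f=f_1$ and $S=(\Q[f_1]-\Q[f_2])\Psi f_2$. Hence $\Psi$ is a contraction for $N_{n-2}$, and its fixed point $u_\eps$ solves \eqref{eq:closed}.

Suppose that another solution agrees with $u_\eps$ on $[0,t_0]$, where $0\le t_0<T'$. By continuity it belongs to some $\A^n_{\delta_0,M''}$ on a longer interval. The same difference estimate, with $f_1=u_\eps$ and a larger $\lambda$, shows that the two solutions agree there. This proves uniqueness.
\end{proof}

It remains to see that solutions of \eqref{eq:LB} almost solve \eqref{eq:closed}.

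\begin{lemma}[Consistency]\label{lem:cons}
Let $m\ge0$, and let $u\in L^\infty(0,T;X^{m+10})$ be real and stable. Then $\Co(u)\in L^\infty(0,T;X^m)$. If also $\partial_tu\in L^\infty(0,T;X^{m+10})$, then
\[
\|\Q[u]u-\Co(u)\|_{L^1(0,T;X^m)}\le C\eps .
\]
\end{lemma}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
For (i), take $F=u$. Lemma~\ref{lem:cons} with $m=n$ gives $\beta\le C\eps$. Proposition~\ref{prop:stab} then gives existence, uniqueness and \eqref{eq:rate}. The limit of $g_\eps$ is identified in Subsection~\ref{sec:corr}. Part (ii) follows from the same proposition with $F\equiv u_0$, as shown in Subsection~\ref{sec:local}.
\end{proof}

\subsection{Proof of the a priori estimate}

We apply $Z=\mathcal H^{m/2}$ to \eqref{eq:lin} and test with $Zw$. The resulting terms are described by the next three lemmas.

\begin{lemma}[Commutators]\label{lem:comm}
Let $m\ge12$ be even, $f\in\A^m_{\delta_0,M}$ and $w\in L^\infty(0,T;X^{m+2})$. Then
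\begin{equation}\label{eq:comm}
Z\Q[f]w=\partial_j\T[\omega_j\omega_l\Gamma]\partial_lZw+\sum\partial_j\T[\omega_jP(\omega)a]Z'w+\mathcal N .
\end{equation}
The sum runs over finitely many polynomials $P$, kernels $a\in\{b,\sigma_+\Gamma\}$ and operators $Z'$ of order at most $m$. The remainder satisfies $\|\mathcal N\|_{L^2((0,t)\times\R^3)}\le C\|w\|_{m,t}$.
\end{lemma}

\begin{lemma}[Dissipation on average in time]\label{lem:coer}
Given $M'$, there are $\delta_1\in(0,\delta_0/2]$ and $\eps_0,c,C>0$ such that the following holds. If $\eps\le\eps_0$, $\|f-F\|_{10,T}\le\delta_1$ and $\|\partial_tf\|_{10,T}\le M'$, then every real $Y\in L^2((0,T)\times\R^3)$ satisfies
\[
I_t(Y):=\int_0^t\!\!\int Y_j\,\T[\omega_j\omega_l\Gamma]Y_l\ud v\ud s\ \ge\ cD_t(Y)-C\int_0^tD_s(Y)\ud s .
\]
\end{lemma}

\begin{lemma}[First order terms]\label{lem:first}
Let $\|f-F\|_{10,T}\le\delta_0$, let $a\in\{b,\sigma_+\Gamma\}$ and let $P$ be a polynomial. Then
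\[
\Big|\int_0^t\!\!\int Y_j\,\T[\omega_jP(\omega)a]W\ud v\ud s\Big|\le CD_t(Y)^{1/2}\|W\|_{L^2((0,t)\times\R^3)} .
\]
\end{lemma}

\begin{proof}[Proof of Theorem~\ref{thm:apriori}]
Let $w\in L^\infty(0,T;X^{m+2})$ be a solution. By \eqref{eq:Qa} it belongs to $W^{1,1}(0,T;X^m)$, so the energy identity for $Zw$ is valid. With $Y=\nabla Zw$, an integration by parts and the three lemmas give
\begin{align*}
\tfrac12\|Zw(t)\|_{L^2}^2+cD_t(Y)\le{}&C\int_0^tD_s(Y)\ud s+C\big(D_t(Y)^{1/2}+\|w\|_{m,t}\big)\|w\|_{L^2(0,t;X^m)}\\
&+C\|w\|_{m,t}\|S\|_{L^1(0,t;X^m)} .
\end{align*}
Put $\Phi(t)=\|w\|_{m,t}^2+\sup_{s\le t}D_s(Y)$, which is finite because $B[\xi]\le|\xi|^2$. Taking the supremum in time and using Young's inequality, we get
\[
\Phi(t)\le C\|S\|^2_{L^1(0,t;X^m)}+C\int_0^t\Phi(s)\ud s .
\]
Gronwall's inequality gives \eqref{eq:apriori}.

For existence, let $\Pi_J$ be the projection onto the first $J$ eigenspaces of $\mathcal H$. By \eqref{eq:T1} below, $\partial_tw_J=\Pi_J(\Q[f]w_J+S)$ is a finite-dimensional linear equation with a bounded causal right-hand side. It has a solution with $w_J(0)=0$ by Picard iteration. As $\Pi_J$ commutes with $Z$, the computation above applies to $w_J$, and \eqref{eq:apriori} holds uniformly in $J$. By \eqref{eq:T1} again, $\Q[f]$ is bounded from $L^2(0,T;X^2)$ to $L^2(0,T;L^2)$. Hence any weak-$*$ limit of the $w_J$ solves \eqref{eq:lin}, and it satisfies \eqref{eq:apriori}.
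\end{proof}

\section{A priori estimate for the non-Markovian system with screening}\label{sec:key}

\subsection{Toolbox}

We measure kernels in two norms:
\[
|a|_N=\sup_{k,\theta,\theta'}\jb\sigma^N|a|,\qquad
[a]_N^2=\sup_{\rho>0}\frac\eps\rho\int_{S^2}\iint\jb\sigma^{2N}|a|^2\ud\theta\ud\theta'\ud\omega .
\]
By Schur's test, $a$ acts on $L^2$ and on $L^\infty$ with norm at most $C|a|_2$. Let $\|\cdot\|_{(N)}$ stand for either $|\cdot|_N$ or $[\cdot]_N$. From $\jb{x+y}^N\le C(\jb x^N+\jb y^N)$ we obtain
\begin{equation}\label{eq:prod}
\|aa'\|_{(N)}\le C\big(\|a\|_{(N)}|a'|_2+|a|_2\|a'\|_{(N)}\big).
\end{equation}

\begin{lemma}[Kernel bounds]\label{lem:ker}
There is $\delta_0>0$ such that the following holds. Let $m\ge10$, $M>0$ and $f,f_1,f_2\in\A^m_{\delta_0,M}$. For $a\in\{\Gamma_0,\kappa,b,\Gamma\}$,
\begin{equation}\label{eq:kerbd}
|a|_{m-3}+[a]_m\le C,\qquad|a_1-a_2|_{m-3}+[a_1-a_2]_m\le C\|f_1-f_2\|_{m,T},
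\end{equation}
where $a_j$ is the kernel built from $f_j$. The kernels $a\in\{b,\sigma_+\Gamma\}$ vanish on the diagonal and satisfy
\begin{equation}\label{eq:kerder}
|\partial_\theta^ja(\theta,\theta')|\le C\jb\sigma^{-3}\qquad\text{for }\theta>\theta',\ j\le2 .
\end{equation}
The only properties of $F$ used here are that it is real, stable and in $W^{1,\infty}(0,T;X^{10})$.
\end{lemma}

\begin{proof}
\textbf{Step 1: The unscreened kernels.} By \eqref{eq:sob}, $|\Gamma_0|_{m-2}\le C\|f\|_{m,T}$. Polar coordinates $\eta=\sigma\omega$ give
\[
[\Gamma_0]_{m+1}^2\le2\int_0^T\!\!\int\jb\eta^{2m+2}|\hat f(s,\eta)|^2\frac{\mathrm d\eta}{|\eta|^2}\ud s\le C\|f\|_{m,T}^2 .
\]
As $\Gamma_0$ and $\kappa$ are linear in $f$, this proves \eqref{eq:kerbd} for them.

\textbf{Step 2: The bound $|b|_2\le C$.} We first freeze the time and argue as in the linear theory of Landau damping \cite{MV}. Let $\kappa^t(\sigma)=\sigma_+\hat F(t,\sigma\omega)$ and $\tilde\kappa^t(z)=\int e^{i\sigma z}\kappa^t\ud\sigma$, so that $\E=1+\hp\tilde\kappa^t$. Two integrations by parts and \eqref{eq:sob} give $|\partial_z^j\tilde\kappa^t|\le C(1+|z|)^{-2}$ for $j\le3$ and $\Im z\ge0$. By stability, $-\tilde\kappa^t/\E$ is holomorphic in the upper half-plane and obeys the same bounds. So it is the transform of a function $b^t(\sigma)$ supported in $\sigma\ge0$, with $|b^t|\le C\jb\sigma^{-3}$. As convolution operators, $R^t=1+\hp b^t$ is the inverse of $1+\hp\kappa^t$.

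Now put $t'=\eps\theta'/\rho$ and $b^\sharp(\theta,\theta')=b^{t'}(\sigma)$. Then $(1+\hp\kappa)(1+\hp b^\sharp)=1+E$, where
\[
E(\theta,\theta')=\hp\,\big((\kappa-\kappa^{t'})R^{t'}\big)(\theta,\theta').
\]
For $\theta'\le\theta_1\le\theta$ we have
\[
|\kappa(\theta,\theta_1)-\kappa^{t'}(\theta-\theta_1)|\le C\Big(\delta_0+\frac\eps\rho(\theta_1-\theta')\Big)\jb{\theta-\theta_1}^{-2}.
\]
Hence $|E|_2\le C(\delta_0+\eps/\rho)$ for the given $k$. Choose $\delta_0$ small and $L$ large. For $\rho\ge L\eps$, the Neumann series for $(1+E)^{-1}$ converges by \eqref{eq:prod}, and $|R-1|_2\le C$. For $\rho\le L\eps$ we have $\Theta\le LT$, and the same bound follows from the Volterra series, because $\kappa$ is bounded. Thus $|b|_2=|\kappa R|_2\le C$.

\textbf{Step 3: Higher weights and differences.} Multiply the identity $(1+\hp\kappa)b=-\kappa$ by $\jb\sigma^N$, with $N\ge1$, and use
\[
|\jb{x+y}^N-\jb y^N|\le C\big(\jb x^N+\jb x\jb y^{N-1}\big).
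\]
We obtain $(1+\hp\kappa)(\jb\sigma^Nb)=G$, where
\[
\|G\|_{(0)}\le C\|\kappa\|_{(N)}(1+|b|_2)+C|\kappa|_3\|b\|_{(N-1)} .
\]
Applying $R$ gives $\|b\|_{(N)}\le C(\|\kappa\|_{(N)}+\|b\|_{(N-1)})$. Also $\|b\|_{(0)}\le C\|\kappa\|_{(0)}$. By induction, $\|b\|_{(N)}\le C\|\kappa\|_{(N)}$. The rest of \eqref{eq:kerbd} follows from \eqref{eq:prod}, from $\Gamma=R\Gamma_0R^*$ and from
\begin{equation}\label{eq:resid}
b_1-b_2=-R_1(\kappa_1-\kappa_2)R_2 .
\end{equation}

\textbf{Step 4: Derivatives.} For $\theta_1\le\theta$, the kernels $\Gamma_0(\theta,\theta_1)$ and $\kappa(\theta,\theta_1)$ involve $f$ only at the time $\theta_1$. By \eqref{eq:sob}, they and their first two $\theta$-derivatives are $O(\jb{\theta-\theta_1}^{-4})$. Since $\kappa$ vanishes on the diagonal, a continuous kernel $a$ satisfies
\[
\partial_\theta(\kappa a)=(\partial_\theta\kappa)a,\qquad\partial_\theta^2(\kappa a)=\hat f_\theta(0)\,a+(\partial_\theta^2\kappa)a .
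\]
We apply this to $b=-\kappa-\hp\kappa b$ and to $\Gamma=\Gamma_0R^*-\hp\kappa\Gamma$. For $\theta>\theta'$, the kernel $(\Gamma_0R^*)(\theta,\theta')$ involves $\Gamma_0(\theta,\theta_1)$ only for $\theta_1\le\theta'$. Thus $\partial_\theta^jb$ and $\partial_\theta^j\Gamma$ are $O(\jb\sigma^{-4})$ for $\theta>\theta'$ and $j\le2$. This proves \eqref{eq:kerder}.
\end{proof}

The second estimate of the next lemma prevents a loss of derivatives when almost all of them fall on the kernel. It plays the role of the elliptic estimates in \cite{W} and of the Radon transform estimates in \cite{DW}.

\begin{lemma}\label{lem:T}
For every kernel $a$,
\begin{align}
\|\T[a]w\|_{L^r(0,t;L^2)}&\le C|a|_2\|w\|_{L^r(0,t;L^2)},\qquad r\in\{2,\infty\},\label{eq:T1}\\
\|\T[\sigma a]w\|_{L^2(0,t;L^2)}&\le C[a]_0\|w\|_{6,t}.\label{eq:T2}
\end{align}
\end{lemma}

\begin{proof}
The first bound is Minkowski's inequality in $\sigma$ and $k$. For the second, Fourier inversion for $w$ gives
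\begin{gather*}
\T[\sigma a]w=(2\pi)^{-6}\int\!\!\int_0^\infty e^{i\xi\cdot v}G_{\xi,\rho}\,\rho^3\ud\rho\ud\xi,\\
G_{\xi,\rho}(s,v)=\int_{S^2}\int_0^\theta e^{i\sigma\omega\cdot v}\hp(\rho\omega)^2\sigma a(\theta,\theta-\sigma)\hat w_{\theta-\sigma}(\xi)\ud\sigma\ud\omega,\qquad\theta=\rho s/\eps .
\end{gather*}
We use Plancherel's theorem in $\eta=\sigma\omega$, for which $\mathrm d\eta=\sigma^2\ud\sigma\ud\omega$:
\[
\|G_{\xi,\rho}(s)\|_{L^2}^2=(2\pi)^3\int_{S^2}\int_0^\theta\hp^4|a|^2|\hat w_{\theta-\sigma}(\xi)|^2\ud\sigma\ud\omega .
\]
By \eqref{eq:sob}, $\|G_{\xi,\rho}\|_{L^2(0,t;L^2)}\le C\jb\rho^{-2p}\jb\xi^{-4}[a]_0\|w\|_{6,t}$. This is integrable against $\rho^3\ud\rho\ud\xi$, since $p>2$.
\end{proof}

We write $a^T\psi(\theta')=\int\psi(\theta)a(\theta,\theta')\ud\theta$.

\begin{lemma}[Gain of two time derivatives]\label{lem:gain}
Let $a$ be causal, vanish on the diagonal, and satisfy $|\partial_\theta^ja|\le L\jb\sigma^{-2}$ for $\theta>\theta'$ and $j\le2$. If $\psi\in L^2(\R)$ is supported in $[0,\Theta]$, then
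\[
\|a^T\psi\|_{L^2(0,\Theta)}\le CL\|\psi\|_{H^{-2}(\R)},
\]
with an absolute constant $C$.
\end{lemma}

\begin{proof}
For $\varphi\in L^2(0,\Theta)$ we have $(a\varphi)'=(\partial_\theta a)\varphi$ and $(a\varphi)''=\partial_\theta a|_{\theta'=\theta}\,\varphi+(\partial_\theta^2a)\varphi$. Both $a\varphi$ and $(a\varphi)'$ vanish at $0$. Extend $a\varphi$ by zero to $\theta<0$, and then to $\theta>\Theta$ by the extension operator for a half-line. The result has $H^2(\R)$ norm at most $CL\|\varphi\|_{L^2}$. The claim follows by duality.
\end{proof}

The last tool says that large wave numbers alone generate the full weight $B$. It is the only place where we use $p\le4$ and the lower bound on $|\hp|$.

\begin{lemma}[Comparison of weights]\label{lem:weight}
Let $y\in\R$, $v\in\R^3$, $\xi\in\mathbb C^3$, $t\le T$ and $K\ge\max(1,\rho_0)$. With $z=y/\rho+\omega\cdot v$ we have
\begin{align}
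\int\big(\jb z^{-6}+(\rho^{-1}+\rho^{-\nu})\jb z^{-4}\big)|\omega\cdot\xi|^2\ud\mu&\le CB(y,v)[\xi],\label{eq:up}\\
\int_{\rho\ge K}\Ra F(t)(\omega,z)\,|\omega\cdot\xi|^2\ud\mu&\ge cK^{2-2p}B(y,v)[\xi],\label{eq:low}
\end{align}
where $c$ and $C$ do not depend on $K$.
\end{lemma}

\begin{proof}
We may assume that $\xi$ is real. Write $N=\jb v$, $\ell=1+|y|/N$ and $q(y)=q(y,v)[\xi]$. Splitting $\xi$ into its parts orthogonal and parallel to $v$, we have
\[
q(y)=\frac1N\Big(|\xi_\perp|^2+\frac{1+y^2}{N^2+y^2}|\xi_\parallel|^2\Big).
\]
So $q$ increases with $|y|$, and $q(\lambda y)\le\lambda^2q(y)$ for $\lambda\ge1$. Moreover $q(y)\le|\xi|^2/N$ for all $y$, and $q(y)\ge c|\xi|^2/N$ for $|y|\ge N/2$. We will use the identity
\begin{equation}\label{eq:sphere}
\int_{S^2}G(\omega\cdot v)|\omega\cdot\xi|^2\ud\omega=\pi\int_{-1}^1G(s|v|)\big((1-s^2)|\xi_\perp|^2+2s^2|\xi_\parallel|^2\big)\ud s .
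\end{equation}

\textbf{Step 1: Upper bound.} For $J\in\{4,6\}$ and $x\in\R$ we claim that
\begin{equation}\label{eq:ang}
\int_{S^2}\jb{x+\omega\cdot v}^{-J}|\omega\cdot\xi|^2\ud\omega\le Cq(x)(1+|x|/N)^{-J}.
\end{equation}
If $|x|\ge2N$, this follows from $|x+\omega\cdot v|\ge|x|/2$. If $|x|\le2N$ and $|v|\le1$, it is immediate. In the remaining case, use \eqref{eq:sphere} and $s^2|v|^2\le2x^2+2(x+s|v|)^2$. They bound the left side by $C(N^{-1}|\xi_\perp|^2+\jb x^2N^{-3}|\xi_\parallel|^2)$, which is at most $Cq(x)$.

Let $(J,\gamma)$ be one of $(6,0)$, $(4,1)$, $(4,\nu)$. We insert $x=y/\rho$ in \eqref{eq:ang} and integrate against $\rho^{3-\gamma}\jb\rho^{-2p}\ud\rho$. For $\rho\le1$, the right side of \eqref{eq:ang} is at most $C\rho^{-2}q(y)\ell^{-4}$. For $\rho\ge1$, it is at most $Cq(y)\min(1,\rho/\ell)^J$. Since $J+\gamma>4\ge2p-4>0$,
\[
\ell^{-4}\int_0^1\rho^{1-\gamma}\ud\rho+\int_1^\infty\rho^{3-\gamma-2p}\min(1,\rho/\ell)^J\ud\rho\le C\ell^{4-2p}.
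\]
This proves \eqref{eq:up}.

\textbf{Step 2: Lower bound.} The probability densities $F(t)$ are bounded in $X^{10}$. Hence they are uniformly Lipschitz and have mass at least $1/2$ in a fixed ball. So $F(t)\ge c$ on a ball $B(v_0,2r)$, where $|v_0|\le C$ and $r\in(0,1]$ is independent of $t$. Consequently $\Ra F(t)(\omega,z)\ge c$ for $|z-\omega\cdot v_0|\le r$.

Put $\bar v=v-v_0$. By \eqref{eq:B}, $q(x,\bar v)$ and $q(x,v)$ are comparable. Consider the set $I=\{s\in[-1,1]:|x+s|\bar v||\le r\}$. If $|\bar v|\le2$ and $|x|\le r/2$, it contains $[-r/4,r/4]$. If $|\bar v|\ge2$ and $|x|\le|\bar v|/4$, it is an interval in $[-3/4,3/4]$ of length $2r/|\bar v|$, and
\[
\int_Is^2\ud s=\frac{2r}{|\bar v|^3}\Big(x^2+\frac{r^2}3\Big).
\]
By \eqref{eq:sphere} with $\bar v$ in place of $v$, there is therefore $c_1\in(0,1]$ such that
\[
\int_{S^2}\Ra F(t)(\omega,x+\omega\cdot v)|\omega\cdot\xi|^2\ud\omega\ge cq(x)\qquad\text{for }|x|\le c_1N .
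\]
Let $\rho_1=K\ell/c_1$. For $\rho\in[\rho_1,2\rho_1]$ we have $|y|/\rho\le c_1N$ and
\[
q(y/\rho)\ge cK^{-2}q(y/\ell)\ge cK^{-2}q(y).
\]
The last inequality holds because either $\ell\le2$ or $|y|/\ell\ge N/2$. Integrating over $[\rho_1,2\rho_1]$ against $\rho^{3-2p}\ud\rho$ gives \eqref{eq:low}.
\end{proof}

\subsection{Proof of Lemmas~\ref{lem:Q} and~\ref{lem:comm}}

Multiplication by $v_j$ commutes with $\T[a]$, and
\begin{equation}\label{eq:leib}
\partial_j\T[a]w=\T[a]\partial_jw+\T[i\sigma\omega_ja]w .
\end{equation}
Repeated use of \eqref{eq:leib} is justified by first restricting $\mu$ to bounded sets, since the bounds below are uniform in this restriction. If $\ord Z\le m$, then $Z\Q[f]w$ is a finite sum of terms
\begin{equation}\label{eq:term}
\T[P(\omega)\sigma^ja]Z'w,\qquad a\in\{b,\Gamma\},\quad j\le m+1,\quad j+\ord Z'\le m+2 .
\end{equation}
If $j\le m-5$, we apply \eqref{eq:T1}. If $j\ge m-4$, then $\ord Z'\le6$ and we apply \eqref{eq:T2}. In both cases the norm of \eqref{eq:term} in $L^2(0,t;L^2)$ is at most
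\begin{equation}\label{eq:termbd}
C\big(|a|_{m-3}+[a]_m\big)\|w\|_{\max(12,\ord Z'),t}.
\end{equation}
With \eqref{eq:kerbd}, this proves \eqref{eq:Qa} and \eqref{eq:Qc}. If $\ord Z\le m-6$, only terms with $j\le m-5$ and $\ord Z'\le m-4$ occur. Then \eqref{eq:T1} with $r=\infty$ gives \eqref{eq:Qb}.

For Lemma~\ref{lem:comm}, we move $Z$ to the right in \eqref{eq:Q}. The commutator $[Z,\partial_j]$ has order at most $m-1$, so all terms containing it are of the form \eqref{eq:term} with $\ord Z'\le m$. The same holds for the terms in which \eqref{eq:leib} puts at least two derivatives from $Z$ on $\Gamma$, or at least one on $b$. These terms form $\mathcal N$, and they are bounded by \eqref{eq:termbd}. What is left is the principal term of \eqref{eq:comm}, the term $\partial_j\T[i\omega_jb]Zw$, and the terms with exactly one derivative from $Z$ on $\Gamma$. The latter have the form $\partial_j\T[\omega_jP(\omega)\sigma_+\Gamma]Z'w$ with $\ord Z'\le m$.\qed

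\subsection{Proof of Lemmas~\ref{lem:coer} and~\ref{lem:first}}

For fixed $k$ and $v$, and for $s\le T$, put $\theta_s=\rho s/\eps$ and
\[
\psi_s(\theta)=e^{i\theta\omega\cdot v}\,\omega\cdot Y_\theta(v)\,\mathbf 1_{[0,\theta_s]}(\theta).
\]
We abbreviate $D_s=D_s(Y)$ and $\av G=\iint\frac\eps\rho\,G\ud\mu(k)\ud v$. The Fourier transform of $\psi_s$ is
\begin{equation}\label{eq:psihat}
\hat\psi_s(z)=\frac\rho\eps\,\omega\cdot\tilde Y_s(\tau,v)\qquad\text{at }z=\frac{\eps\tau}\rho+\omega\cdot v .
\end{equation}
Changing variables from $z$ to $\tau$ and using \eqref{eq:up}, we obtain
\begin{equation}\label{eq:psiD}
\av{\|\psi_s\|_{H^{-3}}^2+(\rho^{-1}+\rho^{-\nu})\|\psi_s\|_{H^{-2}}^2}\le CD_s .
\end{equation}

\begin{proof}[Proof of Lemma~\ref{lem:first}]
The integral to be estimated equals
\[
\av{P(\omega)\textstyle\int_0^{\theta_t}(a^T\psi_t)(\theta')\,e^{-i\theta'\omega\cdot v}W_{\theta'}(v)\ud\theta'} .
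\]
By \eqref{eq:kerder}, Lemma~\ref{lem:gain} and the Cauchy--Schwarz inequality, its modulus is at most
\[
C\av{\rho^{-\nu}\|\psi_t\|_{H^{-2}}^2}^{1/2}\Big(\int\rho^\nu\ud\mu\Big)^{1/2}\|W\|_{L^2((0,t)\times\R^3)} .
\]
We conclude with \eqref{eq:psiD}.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:coer}]
\textbf{Step 1: Factorization.} Fix $t$ and let
\[
\zeta=\hp\,b^T\psi_t,\qquad\chi=\psi_t+\zeta .
\]
Both functions are supported in $[0,\theta_t]$. Denote their restrictions to $[0,\theta_s]$ by $\zeta_s$ and $\chi_s$. Since $I_t(Y)$ is real and $\Gamma=R\Gamma_0R^*$ is Hermitian,
\[
2I_t(Y)=\av{\textstyle\iint\psi_t(\theta)\Gamma(\theta,\theta')\ol{\psi_t(\theta')}\ud\theta\ud\theta'}
=\av{\textstyle\iint\chi(\theta)\Gamma_0(\theta,\theta')\ol{\chi(\theta')}\ud\theta\ud\theta'} .
\]
For a real function $h\in X^{10}$ define
\[
\B_h(\chi_1,\chi_2)=\iint\chi_1(\theta)\hat h(\sigma\omega)\ol{\chi_2(\theta')}\ud\theta\ud\theta'=\int\Ra h(\omega,z)\hat\chi_1(z)\ol{\hat\chi_2(z)}\ud z .
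\]
This form is nonnegative if $h\ge0$. By \eqref{eq:radon}, it is bounded by $C\|h\|_{10}\|\chi_1\|_{H^{-3}}\|\chi_2\|_{H^{-3}}$. For $s_1,s_2\le t$ we have
\[
f(\min(s_1,s_2))=f(t)-\int_0^t\big(\mathbf 1_{s_1<s}+\mathbf 1_{s_2<s}-\mathbf 1_{s_1<s}\mathbf 1_{s_2<s}\big)\partial_sf(s)\ud s .
\]
Inserting this in $\Gamma_0$ yields the exact identity
\[
2I_t(Y)=\av{\B_{f(t)}(\chi,\chi)}-\int_0^t\av{2\Re\B_{\partial_sf}(\chi_s,\chi)-\B_{\partial_sf}(\chi_s,\chi_s)}\ud s .
\]
Hence, for every $\gamma\in(0,1)$,
\begin{equation}\label{eq:split}
2I_t(Y)\ge\av{\B_{F(t)}(\chi,\chi)}-C(\delta_1+\gamma)\av{\|\chi\|_{H^{-3}}^2}-\frac C\gamma\int_0^t\av{\|\chi_s\|_{H^{-3}}^2}\ud s .
\end{equation}

\textbf{Step 2: The positive term.} By \eqref{eq:kerder} and Lemma~\ref{lem:gain},
\begin{equation}\label{eq:zeta}
\|\zeta\|_{L^2}\le C|\hp(k)|\,\|\psi_t\|_{H^{-2}} .
\end{equation}
We have $\B_{F(t)}(\chi,\chi)\ge0$ for every $k$, so the region $\rho<K$ can be dropped. For $\rho\ge K$ we use $\hp^2\le CK^{1-2p}\rho^{-1}$ to get
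\[
\B_{F(t)}(\chi,\chi)\ge\tfrac12\B_{F(t)}(\psi_t,\psi_t)-\B_{F(t)}(\zeta,\zeta)\ge\tfrac12\B_{F(t)}(\psi_t,\psi_t)-CK^{1-2p}\rho^{-1}\|\psi_t\|_{H^{-2}}^2 .
\]
By \eqref{eq:psihat}, \eqref{eq:low} and \eqref{eq:psiD},
\begin{equation}\label{eq:pos}
\av{\B_{F(t)}(\chi,\chi)}\ge\big(cK^{2-2p}-CK^{1-2p}\big)D_t .
\end{equation}
We fix $K$ so large that the factor on the right is a positive number $c_0$.

\textbf{Step 3: The error terms.} Since $\hp^2\le C\rho^{-1}$, the bounds \eqref{eq:zeta} and \eqref{eq:psiD} give
\begin{equation}\label{eq:err1}
\av{\|\chi\|_{H^{-3}}^2}\le CD_t .
\end{equation}
The function $\zeta_s$ depends on $Y$ at times later than $s$, but only weakly. To see this, let $s'=\min(s+\sqrt\eps,t)$ and $L=\rho/\sqrt\eps$. On $[0,\theta_s]$ we write
\[
\zeta=\hp\,b^T\psi_{s'}+\hp\,b^T(\psi_t-\psi_{s'}).
\]
In the second term only $\sigma\ge L$ occurs. If $L\ge1$, we may therefore multiply $b$ by a smooth function of $\sigma/L$ that vanishes on $[0,1/2]$ and equals one on $[1,\infty)$. By \eqref{eq:kerder}, the new kernel satisfies the hypothesis of Lemma~\ref{lem:gain} with constant $C/L$. If $L\le1$, we apply that lemma to $b$ itself. As $\min(1,L^{-2})\le L^{-1}$, in both cases
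\[
\|\zeta_s\|_{L^2}^2\le C\hp^2\Big(\|\psi_{s'}\|_{H^{-2}}^2+\frac{\sqrt\eps}\rho\|\psi_t\|_{H^{-2}}^2\Big).
\]
We combine this with $\chi_s=\psi_s+\zeta_s$, with \eqref{eq:psiD}, and with $\int_0^tD_{s'}\ud s\le\int_0^tD_s\ud s+\sqrt\eps D_t$. The result is
\begin{equation}\label{eq:err2}
\int_0^t\av{\|\chi_s\|_{H^{-3}}^2}\ud s\le C\int_0^tD_s\ud s+C\sqrt\eps D_t .
\end{equation}
Inserting \eqref{eq:pos}--\eqref{eq:err2} in \eqref{eq:split}, we arrive at
\[
2I_t(Y)\ge\big(c_0-C(\delta_1+\gamma+\gamma^{-1}\sqrt\eps)\big)D_t-\frac C\gamma\int_0^tD_s\ud s .
\]
The lemma follows by choosing first $\gamma$ and $\delta_1$, and then $\eps_0$, small enough.
\end{proof}

\section{Appendix}

\subsection{Proof of Lemma~\ref{lem:elim}}

For fixed $k$, equation \eqref{eq:g} is a bounded linear perturbation of a group of isometries of $L^1(\R^6)$, with a continuous source. It therefore has a unique solution. By uniqueness,
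\[
g(k,v',v)=\ol{g(k,v,v')}=g(-k,v,v').
\]
In the fast time, set
\[
U_\theta(v)=e^{i\theta\omega\cdot v}(f_\theta+h_\theta)(v),\qquad V_\theta(v)=i\hp\,e^{i\theta\omega\cdot v}\omega\cdot\nabla f_\theta(v).
\]
Duhamel's formula reads
\begin{equation}\label{eq:duh}
e^{i\theta\omega\cdot(v-v')}g_\theta(v,v')=\int_0^\theta\big(V_{\theta'}(v)\ol{U_{\theta'}(v')}+U_{\theta'}(v)\ol{V_{\theta'}(v')}\big)\ud\theta'.
\end{equation}
For $\theta'\le\theta$ we have $\int e^{-i\theta\omega\cdot v}V_{\theta'}\ud v=-\hp\kappa(\theta,\theta')$. Multiplying \eqref{eq:duh} by $e^{i\theta\omega\cdot v'}$ and integrating in $v'$, we get
\begin{equation}\label{eq:volt}
U_\theta+\hp\int_0^\theta\ol{\kappa(\theta,\theta')}U_{\theta'}\ud\theta'=e^{i\theta\omega\cdot v}f_\theta+\int_0^\theta\ol{G(\theta,\theta')}V_{\theta'}\ud\theta',
\end{equation}
where $G(\theta,\theta')=\int e^{-i\theta\omega\cdot v}U_{\theta'}\ud v$. By Gronwall's inequality, \eqref{eq:volt} has at most one solution in $C([0,\Theta];L^1)$. It is thus enough to check that it is solved by
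\begin{equation}\label{eq:cand}
U_\theta=e^{i\theta\omega\cdot v}f_\theta+\int_0^\theta\big(\hp\,\ol{b(\theta,\theta')}e^{i\theta'\omega\cdot v}f_{\theta'}+\ol{\Gamma(\theta,\theta')}V_{\theta'}\big)\ud\theta',
\end{equation}
since \eqref{eq:cand} is a restatement of \eqref{eq:h}. For this function and $\theta'\le\theta$, we compute
\begin{align*}
G(\theta,\theta')&=(\Gamma_0R^*)(\theta,\theta')-\hp\int_0^{\theta'}\kappa(\theta,\theta_1)\Gamma(\theta_1,\theta')\ud\theta_1\\
&=\Gamma(\theta,\theta')+\hp\int_{\theta'}^\theta\kappa(\theta,\theta_1)\Gamma(\theta_1,\theta')\ud\theta_1 .
\end{align*}
The second line uses $\Gamma_0R^*=(1+\hp\kappa)\Gamma$. Now insert \eqref{eq:cand} in the left side of \eqref{eq:volt}. The terms containing $f$ add up to $e^{i\theta\omega\cdot v}f_\theta$, because $(1+\hp\kappa)R=1$. By Fubini's theorem, the terms containing $V$ add up to $\int_0^\theta\ol{G(\theta,\theta')}V_{\theta'}\ud\theta'$.\qed

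\subsection{Proof of Lemma~\ref{lem:cons}}\label{sec:cons}

\textbf{Step 1: The frozen operator.} Put $N=m+3$. Let $\Gamma_0^t,\kappa^t,b^t,\Gamma^t$ be the convolution kernels on $\R$ obtained from \eqref{eq:ker} with the time-independent function $u(t)$. By the first part of Step~2 and by Step~3 in the proof of Lemma~\ref{lem:ker}, they are $O(\jb\sigma^{-N-4})$. By \eqref{eq:resid} they depend continuously on $u(t)$. Define
\[
\mathcal K=\int\omega\otimes\omega\int_0^\infty e^{i\sigma\omega\cdot v}\Gamma^t(\sigma)\ud\sigma\ud\mu,\qquad
\mathcal P=\int i\omega\int_0^\infty e^{i\sigma\omega\cdot v}b^t(\sigma)\ud\sigma\ud\mu .
\]
These coefficients are bounded together with $m+1$ derivatives in $v$. They are real, so we may take real parts under the integrals. The kernel $\Gamma^t$ is Hermitian and has transform $2\pi\Ra u/|\E|^2$. The kernel $b^t$ has transform $-\tilde\kappa^t/\E$, and
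\[
\Re\Big(\frac{-i\tilde\kappa^t}\E\Big)=\frac{\Im\tilde\kappa^t}{|\E|^2}=-\frac{\pi\Ra(\omega\cdot\nabla u)}{|\E|^2}.
\]
Evaluating everything at $z=\omega\cdot v$, we find
\begin{equation}\label{eq:KP}
\mathcal K=\pi\int\omega\otimes\omega\,\frac{\Ra u}{|\E|^2}\ud\mu,\qquad\mathcal P=-\pi\int\omega\,\frac{\Ra(\omega\cdot\nabla u)}{|\E|^2}\ud\mu .
\end{equation}
Thus $\Co(u)=\nabla\cdot(\mathcal K\nabla u+\mathcal Pu)$, which proves the first claim.

\textbf{Step 2: Comparison of the kernels.} Now let $u$ be Lipschitz in time. By Lemma~\ref{lem:ker} with $F=f=u$, the kernels of $u$ are also $O(\jb\sigma^{-N-4})$. Let $\theta=\rho t/\eps$. For $\theta_1,\theta_2\in[0,\theta]$ and $a\in\{\Gamma_0,\kappa\}$, \eqref{eq:sob} gives
\begin{equation}\label{eq:link}
|a(\theta_1,\theta_2)-a^t(\theta_1-\theta_2)|\le C\frac\eps\rho\big(\theta-\min(\theta_1,\theta_2)\big)\jb{\theta_1-\theta_2}^{-N-4}.
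\end{equation}
The same holds for $a=b$ by \eqref{eq:resid}, in which all intermediate times lie between $\theta_2$ and $\theta_1$.

For $\theta'\le\theta$, the kernel $\Gamma(\theta,\theta')$ is a sum of four terms. Each is an integral, over chains $\theta=\theta_0,\theta_1,\dots,\theta_J=\theta'$ in $[0,\theta]$ with $J\le3$, of a product of links $\Gamma_0$, $\hp b$ or $\hp b^*$. The kernel $\Gamma^t$ has the same form, with frozen links and chains in $(-\infty,\theta]$. Let $\Lambda=\prod_j\jb{\theta_{j-1}-\theta_j}$. Then $\jb\sigma$ and $\jb{\theta-\min_j\theta_j}$ are at most $C\Lambda$, and the integral of $\Lambda^{-2}$ over the intermediate times is bounded.

By \eqref{eq:link}, freezing one link costs at most $C\eps\rho^{-1}\Lambda^{-N-3}$. A chain that visits a negative time has $\Lambda\ge c\jb\theta$. Hence, for $a\in\{b,\Gamma\}$,
\begin{equation}\label{eq:frozen}
|a(\theta,\theta')-a^t(\sigma)|\le C\Big(\frac\eps\rho+\jb\theta^{-2}\Big)\jb\sigma^{-N},\qquad0\le\theta'\le\theta .
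\end{equation}

\textbf{Step 3: Conclusion.} In each term \eqref{eq:term} of $Z\Q[u]u$, with $\ord Z\le m$, we have $j\le N-2$. We replace $a$ by $a^t$, using \eqref{eq:frozen}. We replace $u_{\theta'}$ by $u(t)$, using $\|u_{\theta'}-u(t)\|_{m+2}\le C\eps\sigma/\rho$. Finally we extend the $\sigma$-integral to $(0,\infty)$. By Step~1, the resulting terms add up to $Z\Co(u)$. Collecting the three errors gives
\[
\|\Q[u]u(t)-\Co(u(t))\|_m\le C\int\Big(\frac\eps\rho+\jb{\rho t/\eps}^{-2}\Big)\ud\mu .
\]
The integral of the right side over $(0,T)$ is at most $C\eps\int\rho^{-1}\ud\mu$.\qed

\medskip
The rate is limited by an initial layer. By \eqref{eq:term} and \eqref{eq:kerbd},
\[
\|\partial_tu_\eps(t)\|_{L^2}\le C\int\min(1,\rho t/\eps)\ud\mu,
\]
which is small when $t/\eps$ is small. On the other hand $u(t)=u_0+t\Co(u_0)+o(t)$ in $L^2$. If $\Co(u_0)\ne0$, then $\|u_\eps-u\|_{L^2}\ge c'\eps$ at $t=c\eps$, for a small fixed $c$ and all small $\eps$.

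\subsection{Convergence of the pair correlation}\label{sec:corr}

Fix $t\in(0,T]$ and $k\ne0$. Let $H_\eps(s)=u_\eps(s)+h_\eps(s,k,\cdot)$, where $h_\eps=\int g_\eps\ud v'$. By \eqref{eq:h} and \eqref{eq:kerbd}, $H_\eps$ is bounded in $X^4$ uniformly in $s$ and $\eps$. By \eqref{eq:rate}, \eqref{eq:kerbd} and \eqref{eq:frozen}, we have $H_\eps(s_\eps)\to H$ in $X^4$ whenever $s_\eps\to t$, where
\[
\ol H=u(t)+\hp\int_0^\infty e^{i\sigma\omega\cdot v}\big(b^t(\sigma)u(t)-i\Gamma^t(\sigma)\,\omega\cdot\nabla u(t)\big)\ud\sigma .
\]
Formula \eqref{eq:duh} can be written as
\[
g_\eps(t,k)=i\hp\int_0^{\rho t/\eps}e^{-i\sigma\omega\cdot(v-v')}\Big(\omega\cdot\nabla u_\eps(v)\ol{H_\eps(v')}-H_\eps(v)\,\omega\cdot\nabla u_\eps(v')\Big)\Big|_{t-\eps\sigma/\rho}\ud\sigma .
\]
Test this against $\varphi\in W^{2,\infty}(\R^6)$. Since $X^4\subset W^{2,1}$, two integrations by parts in $v'$ bound the integrand by $C\jb\sigma^{-2}$. By dominated convergence, $g_\eps(t,k)$ tends to
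\begin{equation}\label{eq:gB}
g_B=\hp(k)\,\frac{\omega\cdot\nabla u(t,v)\ol{H(v')}-H(v)\,\omega\cdot\nabla u(t,v')}{\omega\cdot(v-v')-i0}.
\end{equation}
Test functions of $v$ alone, or of $v'$ alone, show that the two marginals of $g_B$ are $H-u(t)$ and $\ol H-u(t)$. So $g_B$ is a steady state of \eqref{eq:g}, and it depends only on $u(t)$.\qed

\subsection{Proof of Theorem~\ref{thm:main}(ii)}\label{sec:local}

We apply Proposition~\ref{prop:stab} with $n+16$ in place of $n$ and with the background $F\equiv u_0$ on $[0,1]$. By \eqref{eq:Qa}, $\beta\le C\sqrt{T'}$. For small $T'$ and all $\eps\le\eps_0$ we obtain solutions with
\[
\|u_\eps-u_0\|_{n+16,T'}\le C\sqrt{T'},\qquad\|\partial_tu_\eps\|_{n+10,T'}\le C .
\]
The embeddings $X^{m+1}\subset X^m$ are compact. Hence a subsequence converges in $C([0,T'];X^{n+15})$ to a function $u$ obeying the same bounds. For small $T'$ this function is stable. By \eqref{eq:Qa} and \eqref{eq:Qc} with $m=12$, the difference $\Q[u_\eps]u_\eps-\Q[u]u$ tends to zero. By Lemma~\ref{lem:cons}, $\Q[u]u$ tends to $\Co(u)$. So $u$ solves \eqref{eq:LB}, and its mass is one.

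It remains to show that $u\ge0$. We write $\Ra u=\Ra u_0+\Ra(u-u_0)$ in \eqref{eq:KP}. Since $c\le|\E|\le C$, the bound \eqref{eq:radon} and Lemma~\ref{lem:weight} with $y=0$ give
\[
\xi\cdot\mathcal K\xi\ge(c-C\sqrt{T'})B(0,v)[\xi]\ge0
\]
for small $T'$. Testing \eqref{eq:LB} with the negative part $u_-$, we get
\[
\frac{\mathrm d}{\mathrm dt}\|u_-\|_{L^2}^2\le\|\nabla\cdot\mathcal P\|_{L^\infty}\|u_-\|_{L^2}^2 .
\]
As $u_-(0)=0$, we conclude that $u_-=0$.\qed

\end{document}
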